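\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Disk}{\mathbb D}
\newcommand{\fP}{\mathfrak P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\sA}{\mathsf A}
\newcommand{\Yr}{Y^{\mathrm{reg}}}
\newcommand{\Xr}{X^{\mathrm{reg}}}
\newcommand{\hG}{\widehat\Gamma}
\newcommand{\HCb}{\overline{\mathrm{HC}}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
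\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\At}{At}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{MainCor}[Main]{Corollary}
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}[Lem]{Proposition}
\numberwithin{equation}{section}

\title[Harish-Chandra bimodules with full support]{Harish-Chandra bimodules with full support:\\ type $E_8$ and unequal parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the Harish-Chandra bimodules with full support between any two filtered quantizations of any conical symplectic singularity. Losev did this for equal quantizations, assuming that no two-dimensional slice has type $E_8$. We remove both restrictions. This proves his conjecture on Kleinian singularities, and it disproves and corrects his conjecture on unequal parameters. The new tool is a nonnegative energy of a bimodule over quantized Kleinian singularities. It obeys a Leibniz rule for tensor products, which forces it to vanish.
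\end{abstract}
\maketitle

\section{Introduction}

\subsection{Previous results}
Let $Y$ be a conical symplectic singularity and $\Gamma=\pi_1(\Yr)$. The filtered quantizations $A_\lambda$ of $Y$ are indexed by points $\lambda$ of a vector space $\fP$ \cite{L2}. Let $\HCb(A_{\lambda'},A_\lambda)$ be the category of Harish-Chandra (HC) $A_{\lambda'}$-$A_\lambda$-bimodules modulo those with proper support.

Losev \cite{L1} identified $\HCb(A_\lambda,A_\lambda)$ with $\Rep(\Gamma/\Gamma_\lambda)$ for a normal subgroup $\Gamma_\lambda$. His main theorem \cite[Theorems 5.1 and 6.1]{L1} computes $\Gamma_\lambda$ when no slice to a codimension $2$ leaf has type $E_8$. The proof uses solvability of the Kleinian groups, and type $E_8$ is left as \cite[Conjecture 1.1]{L1}. For $\lambda'\ne\lambda$ he conjectured an answer when $H^2(\Yr,\C)=0$ \cite[Conjecture 6.2]{L1}, and suggested that projective representations of $\Gamma$ appear in general.

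The two-parameter problem is understood for nilpotent cones by the work of Bernstein and Gelfand \cite{BG}, and for rational Cherednik algebras by the work of Simental \cite{S}. Later papers apply Losev's theorem to unipotent bimodules \cite{LMM} and prove an analogue for HC modules over quantized nilpotent orbits \cite{LY}. To my knowledge, both conjectures have remained open. We solve the problem for all $Y$, $\lambda$ and $\lambda'$.

\subsection{Kleinian singularities}
Let $L=\C x\oplus\C y$ and $S=\C[x,y]$. Let $G\subset\mathrm{SL}(L)$ be a nontrivial finite group, with irreducible representations $U_j$ $(j\in I)$ and averaging idempotent $e$. A \emph{parameter} is a central element $c=\sum c(g)g\in\C G$ with $c(1)=1$. Following \cite{CBH}, put
\[
H_c=\C\langle x,y\rangle\#G/(xy-yx-c),\qquad \sA_c=eH_ce,\qquad
\tau(c)=\Bigl(\tfrac1{|G|}\tr_{U_j}c\Bigr)_{j\in I}.
\]
Let $\delta=(\dim U_j)_j$. Then $\tau$ identifies parameters with the hyperplane $\delta^T\tau=1$ in $\C^I$. Dropping the coordinate of the trivial representation identifies this hyperplane with the Cartan space $\mathfrak h^*$ of the type of $G$. The affine Weyl group $W^a=W\ltimes(\text{root lattice})$ acts on it.

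Call $c$ \emph{dominant} if each coordinate $z$ of $\tau(c)\in\C^I$ has either $\operatorname{Re}z>0$, or $\operatorname{Re}z=0$ and $\operatorname{Im}z\ge0$. Each $W^a$-orbit contains exactly one dominant parameter, which we denote by $\bar c$. To find it, move the real part into the closed fundamental alcove, and then move the imaginary part into the closed chamber of the stabilizer of the real part. The stabilizer of $\bar c$ is a standard parabolic subgroup.

\begin{Main}\label{A}
For every $G$ and all parameters $c,c'$, the category $\HCb(\sA_{c'},\sA_c)$ is equivalent to the category of finite-dimensional representations $V$ of $G$ such that
\[
\bar c'(g)\,g_V=\bar c(g)\,\mathrm{id}_V\qquad\text{for all }g\in G.
\]
A bimodule $B$ corresponds to $V$ when $\gr B$ is isomorphic to $(V\otimes S)^G$ away from the origin.
\end{Main}

\subsection{The general case}
Let $Y_1,\dots,Y_r$ be the codimension $2$ leaves of $Y$, and let $Y^\circ=\Yr\cup\bigcup Y_i$. Fix $y_i\in Y_i$. The formal neighbourhood of $y_i$ is
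\begin{equation}\label{formal}
\widehat Y_i\cong\Disk/G_i,\qquad \Disk=\Spec\C[[x,y,u]],
\end{equation}
where $G_i\subset\mathrm{SL}(L)$ is finite and $u$ denotes coordinates along the leaf. A point $\lambda\in\fP$ has a component $\lambda_0\in H^2(\Yr,\C)$ and components $\lambda_i$ in the Cartan spaces of the $G_i$. Let $c_i$ and $c_i'$ be the \emph{dominant} parameters of $G_i$ in the affine Weyl group orbits of $\lambda_i$ and $\lambda_i'$.

Choose line bundles $\cL_1,\dots,\cL_s$ on $Y^\circ$ whose first Chern classes $\cl(\cL_j)$ form a basis of $H^2(\Yr,\C)$. Let $P\to\Yr$ be the associated $(\C^\times)^s$-bundle, and put $\hG=\pi_1(P)$. This is a finite central extension of $\Gamma$, independent of $\lambda,\lambda'$. The loops in the fibre give central elements $z_1,\dots,z_s$. Since the $\cL_j$ are trivial near $y_i$, there are homomorphisms $\varphi_i:G_i\to\hG$. Details are in Section~\ref{prelim}.

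\begin{Main}\label{B}
Let $Y$ be any conical symplectic singularity and $\lambda,\lambda'\in\fP$. Write $\lambda'_0-\lambda_0=\sum\nu_j\cl(\cL_j)$. Then $\HCb(A_{\lambda'},A_\lambda)$ is equivalent to the category of finite-dimensional representations $V$ of $\hG$ such that
\begin{align}
(z_j)_V&=e^{2\pi\sqrt{-1}\,\nu_j}\,\mathrm{id}_V &&(1\le j\le s),\label{central}\\
c_i'(g)\,\varphi_i(g)_V&=c_i(g)\,\mathrm{id}_V &&(1\le i\le r,\ g\in G_i).\label{local}
\end{align}
The representation $B_\dagger$ attached to $B$ has dimension equal to the generic rank of $\gr B$, and $(B_1\otimes B_2)_\dagger\cong B_{1\dagger}\otimes B_{2\dagger}$.
\end{Main}

\begin{MainCor}\label{C}
\begin{enumerate}
\item Conjecture 1.1 of \cite{L1} holds in all types, including $E_8$. Its subgroup is $G_c=\langle g:\bar c(g)\neq0\rangle$.
\item For every $Y$ there is a monoidal equivalence $\HCb(A_\lambda,A_\lambda)\simeq\Rep(\Gamma/\Gamma_\lambda)$, where $\Gamma_\lambda$ is normally generated by the images of the elements $g\in G_i$ with $c_i(g)\ne0$.
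\end{enumerate}
\end{MainCor}

Write $\zeta=-\mathrm{id}_L$. In type $E_8$, the number of irreducible HC $\sA_c$-bimodules with full support is therefore $9$ if $\bar c=1$, is $5$ if $\bar c=1+\kappa\zeta$ with $\kappa\neq0$, and is $1$ otherwise.

Let $W_Y^{ae}$ be the extended affine Weyl group of $Y$, recalled in (F2) below. Conjecture 6.2 of \cite{L1} predicts, when $H^2(\Yr,\C)=0$, that $\HCb(A_{\lambda'},A_\lambda)\neq0$ if and only if $\lambda'\in W_Y^{ae}\lambda$.

\begin{MainCor}\label{D}
\begin{enumerate}
\item For every $Y$, we have $\lambda'\in W^{ae}_Y\lambda$ if and only if there is a HC $A_{\lambda'}$-$A_\lambda$-bimodule of rank one.
\item Conjecture 6.2 of \cite{L1} is false. It fails for the Kleinian singularities of types $D_{2m}$ $(m\ge2)$, $E_6$, $E_7$ and $E_8$.
\end{enumerate}
\end{MainCor}

The main new argument is the case-free proof of Theorem~\ref{A} in Section~\ref{klein}. The reduction to slices in Sections~\ref{reg} and~\ref{general} follows the strategy of \cite{L1,LY}: quantize a local system on $\Yr$, then test on slices whether it extends. We prove the two-parameter statements that this requires.

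\section{Preliminaries}\label{prelim}

Put $R=\C[Y]$, and let $-d$ be the degree of its Poisson bracket. The complement of $Y^\circ$ has codimension at least $4$.

\subsection{Quoted results}
We use the following facts.

\smallskip\noindent\textbf{(F1)} \emph{Parameters} (\cite[\S2.3]{L1}, \cite{L2}). Let $X\to Y$ be a $\mathbb Q$-factorial terminalization. Then $\fP=H^2(\Xr,\C)$. Restriction to $\Yr$ and to the resolved slices gives
\[
\fP=H^2(\Yr,\C)\oplus\bigoplus_{i=1}^r(\mathfrak h_i^*)^{\pi_i},
\]
where $\pi_i=\pi_1(Y_i)$ acts by diagram automorphisms. Up to sign, the classes of the prime exceptional divisors over $Y_i$ are the sums over the $\pi_i$-orbits of simple roots.

There is a graded flat $\C[\fP][h]$-algebra $A_{\fP,h}$, commutative modulo $h$, with $\fP^*$ and $h$ in degree $d$. The substitution $\alpha\mapsto\alpha(\lambda)h$ $(\alpha\in\fP^*)$ gives a graded quantization $A_{\lambda,h}$ of $R$, and $A_\lambda=A_{\lambda,h}/(h-1)$. The quantization $A_{\lambda,h}$ depends only on the orbit of $\lambda$ under $W_Y=\prod W_i^{\pi_i}$. For $Y=\C^2/G$ and $\lambda=\tau(c)$, it is the homogeneous version of $\sA_c$, defined by $xy-yx=hc$.

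\smallskip
Let $\hbar^d=h$. The Rees algebra of $A=A_\lambda$ is $\bA=\C[\hbar]\otimes_{\C[h]}A_{\lambda,h}$. Primes will refer to $\lambda'$. Both $\bA/h$ and $\bA'/h$ equal $R[\hbar]/(\hbar^d)$, and we say that $a'\in\bA'$ and $a\in\bA$ \emph{match} if their images there agree. All bimodule filtrations are exhaustive and bounded below. A filtration on an $A'$-$A$-bimodule $B$ is \emph{good} if $\gr B$ is finitely generated over $R$ and the Rees bimodule $\bB$ satisfies
\begin{equation}\label{HC}
a'b-ba\in h\bB\qquad\text{for all $b\in\bB$ and all matching $a',a$}.
\end{equation}
The bimodule is HC if it has a good filtration. Its rank $\rk B$ is the generic rank of $\gr B$, and $\HCb$ is the quotient by the bimodules of rank $0$. Multiplying all degrees by $m$ does not change these notions: one rescales a filtration, or keeps every $m$-th term. So we may assume that $d$ is even.

\smallskip\noindent\textbf{(F2)} \emph{Translations} (\cite[\S4.6]{L1}, \cite[\S5.1]{BPW}). For a line bundle $\cL$ on $\Xr$ there is a HC $A_{\lambda+\cl(\cL)}$-$A_\lambda$-bimodule whose associated graded restricts to $\cL$ on $\Yr$. This fixes our sign convention. The group $W^{ae}_Y$ is generated by $W_Y$ and the translations by these classes.

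\smallskip\noindent\textbf{(F3)} \emph{Periods} (\cite[Corollary 2.3 and \S2.3]{L1}). The microlocalization of $A_{\lambda,h}$ to $\Yr$ has period $\lambda_0$. On a $\C^\times$-stable affine open subset of $\Yr$, graded quantizations with equal periods are isomorphic.

\smallskip\noindent\textbf{(F4)} \emph{Slices} (\cite[Lemmas 2.10 and 2.14]{L1}, \cite[\S3]{L3}). Let $\tau(c)=\lambda_i$. The completion $\widehat\bA$ at $y_i$ is isomorphic to the completed tensor product of the Rees algebra of $\sA_c$ and the homogeneous Weyl algebra $\mathbb W$ in the variables $u$. Here $x,y,u$ have degree $d/2$. The decomposition exists over $\fP$, so its reduction modulo $h$ is the same for all $\lambda$. We take this reduction as \eqref{formal}. The Euler derivations $\mathsf{eu}$ of $\bA$ and $\mathsf{eu}_0$ of the tensor product satisfy $\mathsf{eu}_0=\mathsf{eu}+h^{-1}\operatorname{ad}a$, with $a$ in the completion of $A_{\lambda,h}$.

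\smallskip\noindent\textbf{(F5)} The group $\Gamma$ is finite, since it is the regional fundamental group of the klt singularity at the vertex of $Y$ \cite{Br}.

\subsection{Two lemmas}
The first assertion of the next lemma is known (compare \cite{LMM}). We include a proof.

\begin{Lem}\label{chern}
Line bundles $\cL_1,\dots,\cL_s$ as in the introduction exist, and $\hG$ is finite.
\end{Lem}
\begin{proof}
Let $Z\to Y$ be a $\C^\times$-equivariant projective resolution which is an isomorphism over $\Yr$. Its open Bia{\l}ynicki-Birula cell $Z_0$ is an affine space bundle over a smooth projective variety $F\subset Z$. The projection to $F$ extends to the complement of a subset of $Z$ of codimension at least $2$, so $H^2(Z)\to H^2(F)$ is onto. Since $Y$ is affine with rational singularities, $H^2(Z^{an},\cO)=0$. Hence $H^{0,2}(F)=0$. Thus divisor classes span $H^2(Z_0)$, and so they span $H^2(Z)$.

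As $Y^\circ$ has quotient singularities and its complement has codimension at least $4$, we have $H^2(\Yr)=H^2(Y^\circ)=IH^2(Y)$. By the decomposition theorem, $H^2(Z)\to H^2(\Yr)$ is onto. Every divisor on $Y^\circ$ is $\mathbb Q$-Cartier, so the $\cL_j$ exist.

In the exact sequence $\pi_2(\Yr)\to\Z^s\to\hG\to\Gamma\to1$, the first map pairs a sphere with the classes $\cl(\cL_j)$. These stay independent on the finite universal cover, where $\pi_2=H_2$. So the first map has finite cokernel.
\end{proof}

\begin{Lem}\label{dominant}
The point $\bar\lambda=(\lambda_0,\tau(c_1),\dots,\tau(c_r))$ lies in $\fP$. Moreover $\lambda=w\bar\lambda+\cl(\cO(D))$ for some $w\in W_Y$ and some exceptional divisor $D$ on $\Xr$.
\end{Lem}
\begin{proof}
The group $\pi_i$ fixes $\lambda_i$ and preserves dominance, so it fixes $\bar\lambda_i$. It therefore fixes the unique shortest element of $W_i^a$ taking $\bar\lambda_i$ to $\lambda_i$. The linear part of this element lies in $W_i^{\pi_i}$. Its translation part is an integral combination of orbit sums of simple roots. Now use (F1).
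\end{proof}

\subsection{The bundles $\cV_\nu(V)$}\label{bundles}
We take $P=\Spec_{\Yr}\bigoplus_{m\in\Z^s}\bigotimes_j\cL_j^{m_j}$. Let $\xi_j$ be the vector field acting by $m_j$ on the $m$-th summand. Regard $\hG$ as the deck group of the universal cover $\widetilde P$, and let $z_j$ be the flow of $\xi_j$ at time $2\pi\sqrt{-1}$.

Let $\Disk^\times=\Disk\setminus\{x=y=0\}$ and $\widehat Y_i^\times=\Disk^\times/G_i$. Trivializing the $\cL_j$ on $\widehat Y_i$ gives a map $\widehat Y_i^\times\to P$. By purity, $\Disk^\times$ is simply connected. So this map lifts to a map $\Disk^\times\to\widetilde P$, which is equivariant for a homomorphism $G_i\to\hG$. This homomorphism is $\varphi_i$.

For $V$ satisfying \eqref{central}, let $\cV_\nu(V)$ be the sheaf on $\Yr$ of $\hG$-equivariant functions $f:\widetilde P\to V$ with $\xi_jf=\nu_jf$. The map $\widetilde P\to\Yr$ is a torsor under the group generated by $\hG$ and the flows of the $\xi_j$, and $\cV_\nu(V)$ is an associated vector bundle. This gives the following properties.

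\smallskip\noindent\textbf{(V1)} We have $\cV_\nu(V)\otimes\cV_{\nu'}(V')=\cV_{\nu+\nu'}(V\otimes V')$. For integral $\nu$, we have $\cV_\nu(\C)=\bigotimes\cL_j^{\nu_j}$.

\smallskip\noindent\textbf{(V2)} Let $\widetilde Y$ be the universal cover of $\Yr$. Then
\[
\mathcal Hom(\cV_\nu(V),\cV_\nu(V'))=(\Hom(V,V')\otimes\cO_{\widetilde Y})^\Gamma .
\]
The algebra $\C[\widetilde Y]$ is $\mathbb Q_{\ge0}$-graded, with $\C$ in degree $0$. Taking degree $0$ parts of mutually inverse bundle maps shows that, for fixed $\nu$, \emph{the vector bundle $\cV_\nu(V)$ determines $V$}.

\smallskip\noindent\textbf{(V3)} The pullback of $\cV_\nu(V)$ to $\widehat Y_i^\times$ is $(\varphi_i^*V\otimes\cO_{\Disk^\times})^{G_i}$. It determines $\varphi_i^*V$: pull back to $\Disk^\times$, take global sections, and take the fibre at $0$. The same description holds at every point of $Y_i$. Hence the direct image of $\cV_\nu(V)$ on $Y^\circ$ is maximal Cohen--Macaulay.

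\section{Bimodules on the regular locus}\label{reg}

\subsection{Lattices}
Let $Z$ be an open subset of $\Yr$, or one of the $\widehat Y_i^\times$. In the second case, the sheaves of forms and vector fields on $Z$ are those pulled back from $\Yr$. Let $\cD$ be the $\hbar$-adically complete microlocalization to $Z$ of $\bA$, respectively of $\widehat\bA$. A \emph{lattice} on $Z$ is a locally free right $\cD$-module $\cB$ of finite rank, with a $\C[\hbar]$-algebra map $\bA'\to\End_\cD\cB$ such that \eqref{HC} holds for local sections. ``Graded'' means $\C^\times$-equivariant.

The Poisson scheme $Y_\fP=\Spec(A_{\fP,h}/h)$ is smooth along $\Yr$. The restriction $\cP$ of its cotangent sheaf is a Lie algebroid, with bracket $[df,dg]=d\{f,g\}$ and anchor $df\mapsto\{f,\cdot\}$. It is an extension
\[
0\to\fP^*\otimes\cO\to\cP\to T_{\Yr}\to0 .
\]
Pushing out along $\mu\in\fP$ gives a graded Picard algebroid $\cP_\mu$, which is linear in $\mu$ for the Baer sum. Take $\mu=\lambda'-\lambda$. A \emph{twisted local system} is an $\cO$-coherent $\cP_\mu$-module. It is automatically locally free.

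Let $\cB$ be a lattice, and let $\tilde a\in A_{\fP,h}$ specialize to $a'$ and $a$. The operator $b\mapsto h^{-1}(a'b-ba)$ induces an operator $\nabla_f$ on $\cB/\hbar$, which depends only on $f=\tilde a\bmod h$. Directly from the definition,
\begin{gather*}
\nabla_{fg}=f\nabla_g+g\nabla_f,\qquad \nabla_f(gv)=g\nabla_fv+\{f,g\}v,\\
[\nabla_f,\nabla_g]=\nabla_{\{f,g\}},\qquad \nabla_\alpha=\alpha(\mu)\quad(\alpha\in\fP^*).
\end{gather*}
So $\cB/\hbar$ is a twisted local system. In the same way, $\gr B|_{\Yr}$ is a graded twisted local system for any good filtration on $B$. In particular it is locally free, so $\Loc\bB=\bB\otimes_\bA\cD$ is a graded lattice on $\Yr$.

\begin{Lem}\label{twisted}
For irreducible $V$ satisfying \eqref{central}, the bundle $\cV=\cV_\nu(V)$ has a structure of a simple graded twisted local system with only scalar endomorphisms. For this structure, $\C^\times$ acts trivially on $H^*_\dR(Z,\mathcal End\,\cV)$ for every stable open $Z\subset\Yr$. Every graded twisted local system on $\Yr$ is a direct sum of grading shifts of these.
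\end{Lem}
\begin{proof}
If $\mu=\cl(\cL)$ for a line bundle $\cL$ on $\Xr$, then $\cP_\mu$ acts on $\cL|_{\Yr}$ by (F2). So it is equivariantly isomorphic to the Atiyah algebroid $\At(\cL|_{\Yr})$. The space $\fP$ is spanned by the classes of exceptional divisors and of extensions of the $\cL_j$. By linearity, $\cP_\mu\cong\sum\nu_j\At(\cL_j)$ equivariantly for every $\mu$.

Thus a twisted local system is a module over the invariant vector fields on $P$ on which $\xi_j$ acts by $\nu_j$. The bundle $\cV_\nu(V)$ is such a module. Taking monodromy on $P$ shows that $V\mapsto\cV_\nu(V)^{an}$ is an equivalence from representations satisfying \eqref{central} to analytic twisted local systems.

Choose $\C^\times$-linearizations of the $\cL_j$. They lift the Euler field to a field $\xi_0$ on $\widetilde P$. Its flow at time $2\pi\sqrt{-1}$ is central in $\hG$, so it acts on an irreducible $V$ by a scalar $e^{2\pi\sqrt{-1}w}$. Then $\xi_0-w$ defines a grading on $\cV$. The induced grading derivation of $\mathcal End\,\cV$ is the covariant derivative along the Euler field. By Cartan's formula it acts by zero on de Rham cohomology.

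Now let $\cV'$ be any graded twisted local system. The analytic morphisms $\cV\to\cV'$ form a finite-dimensional representation of $\C^\times$, so they are spanned by homogeneous ones. It remains to see that a homogeneous holomorphic section of a graded vector bundle on $\Yr$ is algebraic. Since $\Yr$ is quasi-affine, the bundle is a subbundle of a graded trivial bundle. A homogeneous holomorphic function on $\Yr$ extends to the normal cone $Y$, and is therefore regular.
\end{proof}

\begin{Lem}\label{lift}
Let $\cB_1,\cB_2$ be lattices on $Z$. Let $\phi_0$ be a flat section of the flat bundle $\cE=\mathcal Hom(\cB_1/\hbar,\cB_2/\hbar)$.
\begin{enumerate}
\item If $H^1_\dR(Z,\cE)=0$, then $\phi_0$ lifts to a morphism of lattices.
\item Suppose that the lattices are graded, $\phi_0$ has degree $0$, and $H^1_\dR(Z,\cE)$ vanishes in negative degrees. Then $\phi_0$ has a graded lift. It is unique if $H^0_\dR(Z,\cE)$ also vanishes in negative degrees.
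\end{enumerate}
\end{Lem}
\begin{proof}
For $a'\in A_{\lambda',h}$ define an operator on $\mathcal H=\mathcal Hom_\cD(\cB_1,\cB_2)$ by $\partial_{a'}\phi=h^{-1}(a'\phi-\phi a')$. This makes sense by \eqref{HC}. On $\mathcal H/\hbar=\cE$ it is the covariant derivative along the Hamiltonian field of $a'\bmod h$. We have
\[
\partial_{a'b'}\phi=a'\,\partial_{b'}\phi+(\partial_{a'}\phi)\,b',\qquad
[\partial_{a'},\partial_{b'}]=\partial_{h^{-1}[a',b']}.
\]
Suppose that a section $\phi$ of $\mathcal H/\hbar^k$, $k\ge1$, is killed by all $\partial_{a'}$. Choose lifts $\phi_\alpha$ on an affine cover. By the first identity, $a'\mapsto\hbar^{-k}\partial_{a'}\phi_\alpha\bmod\hbar$ is a derivation from $R$ to $\cE$. Via the symplectic form it is an $\cE$-valued $1$-form. By the second identity this form is closed.

These forms and the sections $\hbar^{-k}(\phi_\alpha-\phi_\beta)\bmod\hbar$ make up a \v Cech--de Rham $1$-cocycle. Its class vanishes exactly when $\phi$ lifts to a section of $\mathcal H/\hbar^{k+1}$ killed by all $\partial_{a'}$. Two such lifts differ by $\hbar^k$ times a flat section of $\cE$. In the graded case we use a stable cover and homogeneous lifts, and then both the cocycle and the flat section have degree $-k$. Induction on $k$ finishes the proof.
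\end{proof}

\begin{Lem}\label{quantize}
For irreducible $V$ satisfying \eqref{central}, there is a graded lattice $\cB_V$ on $\Yr$ with $\cB_V/\hbar\cong\cV_\nu(V)$. Every graded lattice on $\Yr$ is a direct sum of shifts of these.
\end{Lem}
\begin{proof}
Cover $\Yr$ by stable affine open sets $U$ on which all $\cL_j$ are trivial. Both periods vanish on such a $U$. So (F3) gives a graded isomorphism $\cD'|_U\cong\cD|_U$ which is the identity modulo $h$. It makes $\cD|_U$ a graded lattice of rank one. Call its reduction $\cV_0$. Then $\cV_\nu(V)|_U=\cV_0\otimes\cF$ for a graded flat bundle $\cF$.

Let $J$ be the jet bundle of $\cD|_U$ \cite[\S2.1]{L1}. It is a sheaf of $\cO_U$-algebras with a flat connection, whose flat sections are $\cD|_U$, and $J/\hbar=J^\infty\cO_U$. Taylor expansion identifies $\cF\otimes J^\infty\cO_U$ with the jet bundle of $\cF$, whose de Rham complex is a resolution of $\cF$. So the flat sections of $\cF\otimes J$ form a complete $\hbar$-flat $\cD|_U$-bimodule with reduction $\cF$. On this reduction the operators $h^{-1}\operatorname{ad}a$ induce the given connection. Letting $\bA'$ act through $\cD'|_U\cong\cD|_U$ gives a graded lattice with reduction $\cV_0\otimes\cF$.

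By Lemmas \ref{twisted} and \ref{lift}(2), on each overlap the identity of $\cV_\nu(V)$ lifts to a unique graded isomorphism between these local lattices. Uniqueness gives the cocycle condition, so they glue to a lattice $\cB_V$.

For any two graded lattices on $\Yr$, we have $H^1_\dR(\Yr,\cE)=0$ by (V2), since $\widetilde Y$ is simply connected. So the decomposition in Lemma \ref{twisted} lifts.
\end{proof}

\subsection{The invariant $B_\dagger$}

\begin{Prop}\label{dagger}
For each HC bimodule $B$ there is a representation $B_\dagger$ satisfying \eqref{central}, unique up to isomorphism, such that $\gr B|_{\Yr}\cong\cV_\nu(B_\dagger)$ for every good filtration. Moreover:
\begin{enumerate}
\item $\HCb(A',A)$ is semisimple, its simple objects have only scalar endomorphisms, and $\dagger$ sends them to pairwise non-isomorphic irreducible representations.
\item An irreducible $V$ has the form $B_\dagger$ if and only if $\cB_V$ has a nonzero homogeneous global section.
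\item $(B_1\otimes B_2)_\dagger\cong B_{1\dagger}\otimes B_{2\dagger}$.
\item The same representations occur for $(\lambda',\lambda)$ as for $(\bar\lambda',\bar\lambda)$.
\end{enumerate}
\end{Prop}
\begin{proof}
For a graded lattice $\cB$ on $\Yr$, let $\mathbf S(\cB)$ be the span of its homogeneous global sections. Then $\mathbf S(\cB)/\hbar$ embeds in the finitely generated $R$-module $H^0(\Yr,\cB/\hbar)$. So $\mathbf S(\cB)$ is the Rees bimodule of a HC bimodule of rank at most $\rk\cB$. For $\cB=\cB_V$, call this bimodule $B_V$.

The associated graded of a nonzero sub-bimodule of $B_V$ restricts to a nonzero twisted local subsystem of $\cV_\nu(V)$, hence to all of it. So if $B_V\ne0$, then $B_V$ is simple in $\HCb$ and $\Loc\mathbf S(\cB_V)=\cB_V$.

For any $B$, the map $\bB\to\mathbf S(\Loc\bB)$ becomes split injective after applying $\Loc$. Comparing ranks shows that it gives an isomorphism in $\HCb$. By Lemma \ref{quantize}, $B$ is therefore isomorphic in $\HCb$ to a direct sum of bimodules $B_V$, one for each summand of $\Loc\bB$. By ranks again, all of them are nonzero.

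Any two good filtrations are contained in shifts of each other. So $B\mapsto(\Loc\bB)[\hbar^{-1}]$ is a well-defined exact functor, faithful on $\HCb$. The leading $\hbar$-coefficient of a nonzero graded morphism $\cB_V[\hbar^{-1}]\to\cB_{V'}[\hbar^{-1}]$ is a nonzero morphism of twisted local systems. Hence $V\cong V'$. If $V=V'$, this coefficient is a scalar, so by homogeneity it occurs in order $\hbar^0$. Subtracting the scalar must then leave zero. Together with (V2), this proves the first assertion, (1) and (2).

The tensor product filtration is good. Its associated graded agrees with $\gr B_1\otimes_R\gr B_2$ on $\Yr$, because the higher Tor modules vanish there. So (3) follows from (V1). By Lemma \ref{dominant}, (F1) and (F2), there are bimodules between $A_\lambda$ and $A_{\bar\lambda}$, in both directions, whose invariant is the trivial representation. The same holds for $\lambda'$. So (4) follows from (3).
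\end{proof}

\section{The Kleinian case}\label{klein}

In this section $Y=\C^2/G$, $\deg x=\deg y=1$ and $d=2$. Here $s=0$, $\hG=G$, and $\cV(V)$ is the sheaf of $(V\otimes S)^G$. Write $H=H_c$, $H'=H_{c'}$, $\tau=\tau(c)$ and $\tau'=\tau(c')$. Recall that $\gr H=S\#G$ \cite{CBH}. Let $\sigma:S\to H$ be symmetrization. Let $e_j\in\C G$ be a primitive idempotent with $\C Ge_j\cong U_j$.

\subsection{Traces}
The following lemma is a special case of the results of \cite{KT}. Here is a short proof.

\begin{Lem}\label{HH}
Up to scalars, the only linear relation among the classes of the $e_j$ in $H/[H,H]$ is $\sum\tau_je_j=0$.
\end{Lem}
\begin{proof}
The relation says that $c=[x,y]$ has class zero. So it suffices to show that the conjugacy classes other than $\{1\}$ give a basis of $H/[H,H]$. Consider the maps
\[
H\xrightarrow{\partial_2}L\otimes H\xrightarrow{\partial_1}H,\qquad
\partial_2f=x\otimes[y,f]-y\otimes[x,f],\qquad \partial_1(v\otimes f)=[v,f].
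\]
Since $\partial_1\partial_2f=[c,f]$, the invariants under conjugation by $G$ form a complex. Its zeroth homology is $H/[H,H]$.

Use $\sigma$ to write $H=\bigoplus S^kg$. For $f\in S^k$ we have $[v,fg]\in(v-g(v))fg+H_{\le k-1}$, and the component of $[v,f]$ in $S^{k-1}\cdot1$ is $\{v,f\}$. Give $S^kg$ the following weights in the three terms:
\[
\begin{array}{c|ccc}
 &\text{left}&\text{middle}&\text{right}\\\hline
g=1&k-2&k-1&k\\
g\ne1&k&k-1&k-2
\end{array}
\]
The maps do not increase weight. Their associated graded maps are triangular for the splitting into $g=1$ and $g\neq1$. The diagonal blocks are de Rham differentials for $g=1$, and Koszul differentials for $g\ne1$, where $1-g$ is invertible on $L$.

So in each weight $w\ge-1$, the map $\gr\partial_2$ is injective and $\gr\partial_1$ is surjective. The outer terms add up to $(S^{w+2}\oplus S^w)\otimes\C G$. As a $G$-module this is isomorphic to the middle term $L\otimes S^{w+1}\otimes\C G$. Hence the invariant complex is exact in weight $w$. What remains is the part of weight $-2$, namely $\C\to0\to(\bigoplus_{g\ne1}\C g)^G$.
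\end{proof}

\subsection{The defect matrix}
Call a filtration $F$ on an $H'$-$H$-bimodule $M$ \emph{good} if $\gr M$ is finitely generated and
\begin{equation}\label{HCH}
\sigma'(f)m-m\sigma(f)\in F_{n+k-2}\qquad(f\in(S^k)^G,\ m\in F_n).
\end{equation}
Call $M$ HC if it has such a filtration. The left side of \eqref{HCH} induces operators $\nabla_f$ on $\gr M$. The regular bimodule is HC, since $\sigma(f)$ commutes with $G$ and $[\sigma(f),L]\subset H_{\le k-1}$. Subquotients and tensor products of HC bimodules are HC.

If $M$ is HC, so is the $\sA_{c'}$-$\sA_c$-bimodule $eMe$. Put $M_\dagger=(eMe)_\dagger$ and $\rk M=\rk eMe$. Conversely, if $B$ is a HC $\sA_{c'}$-$\sA_c$-bimodule, then
\[
M(B)=H'e\otimes_{\sA_{c'}}B\otimes_{\sA_c}eH
\]
is HC and $eM(B)e=B$.

For a finite-dimensional $G$-bimodule $K$, let $[K]$ be the matrix $(\dim e_iKe_j)_{i,j\in I}$. Then $[K\otimes_GK']=[K][K']$. For a representation $V$, let $[V]$ be the matrix of tensoring with $V$ on the representation ring. The matrices $[V]$ commute with each other. The affine Cartan matrix is $C=2-[L]$, and $\delta^TC=0$. For a graded $G$-bimodule or representation $K$, put $p_K(q)=\sum[K_n]q^n$. The Koszul complex gives
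\[
p_{S\#G}=D(q)^{-1},\qquad D(q)=1-q[L]+q^2,\qquad D(1)=C.
\]

Let $K$ be a graded $\nabla$-stable subquotient bimodule of $\gr M$. By Lemma \ref{twisted}, $eKe$ agrees away from the origin with $(V\otimes S)^G$ for a graded representation $V$, and $V$ is additive in exact sequences of such $K$. Put $K_V=V\otimes(S\#G)$. Here $G$ acts diagonally on the left, and the other actions are on the second factor.

Since $G$ acts freely on $\C^2\setminus0$, the idempotent $e$ gives a Morita equivalence away from the origin. So $K$ agrees with $K_V$ there. As $K_V$ is reflexive, we get a graded bimodule map $K\to K_V$ with finite-dimensional kernel and cokernel. Thus
\begin{equation}\label{hilb}
p_K(q)=p_V(q)D(q)^{-1}-E_K(q),\qquad E_K=p_{\mathrm{coker}}-p_{\ker}.
\end{equation}
The Laurent polynomial $E_K$ is additive in $K$. We also see that $\rk M=0$ if and only if $\dim M<\infty$. Define the \emph{defect matrix} $E(M)=E_{\gr M}(1)$.

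\begin{Lem}\label{defect}
The matrix $E(M)$ does not depend on the good filtration, and it is additive in exact sequences. If $M$ has no nonzero finite-dimensional sub-bimodule, then its entries are nonnegative.
\end{Lem}
\begin{proof}
Two good filtrations $F,F'$ are joined, up to shift, by the good filtrations $F_n+F'_{n+k}$, $k\in\Z$. So we may assume $F_n\subset F'_n\subset F_{n+1}$. Put $K=\bigoplus F'_n/F_n$ and $K'=\bigoplus F_n/F'_{n-1}$. There are exact sequences, compatible with $\nabla$,
\begin{equation}\label{adjacent}
0\to K_{n-1}\to\gr^F_nM\to K'_n\to0,\qquad 0\to K'_n\to\gr^{F'}_nM\to K_n\to0 .
\end{equation}
The two Laurent polynomials are therefore $qE_K+E_{K'}$ and $E_K+E_{K'}$, which agree at $q=1$. Additivity follows by using induced filtrations.

For the last assertion, it suffices to find a good filtration with $\gr M$ torsion-free over $S^G$, because then $\gr M\to K_V$ is injective. Start with any good $F$. The torsion $T\subset\gr M$ is a finite-dimensional sub-bimodule, and it is $\nabla$-stable by the Leibniz rule. Say it lies in degrees $\le n_0$. Let $F'_n$ be the preimage of $T_{n+1}$ in $F_{n+1}$. Then $F'$ is good, and by \eqref{adjacent} the torsion of $\gr^{F'}M$ lies in degrees $\le n_0-1$.

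Iterate to get filtrations $F^{(k)}$. All have $F^{(k)}_{n_0}=F_{n_0}$. If the torsion never vanishes, the spaces $F^{(k)}_{n_0-k}$ form a decreasing sequence of nonzero finite-dimensional spaces. Take $m\ne0$ in their intersection. Then $H'_{\le a}mH_{\le b}\subset F^{(a+b)}_{n_0}=F_{n_0}$ for all $a,b$. So $m$ generates a finite-dimensional sub-bimodule, a contradiction.
\end{proof}

The element $c=[x,y]$ has trace zero on every finite-dimensional module. So every finite-dimensional $H'$-$H$-bimodule $T$ satisfies
\begin{equation}\label{findim}
[T]\tau=0 .
\end{equation}

\begin{Lem}\label{linear}
Let $M$ be HC, and put $V=M_\dagger$, $n=\dim V$ and $E=E(M)$. Then
\[
([V]-CE)\,\tau=n\tau',\qquad \tau'^{\,T}([V]-EC)=n\tau^T .
\]
\end{Lem}
\begin{proof}
A finite graded projective resolution of $(\gr M)e_j$ over $S\#G$ lifts to a resolution of $Me_j$ by finite sums of the modules $H'e_i$. Comparing Hilbert series, the alternating multiplicity of $H'e_i$ is the $(i,j)$ entry of
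\[
\Phi=\bigl(D(q)\,p_{\gr M}(q)\bigr)\big|_{q=1}=[V]-CE .
\]
In particular, endomorphisms of the left module $M$ have a Hattori--Stallings trace in $H'/[H',H']$, which vanishes on commutators. Right multiplication by $c$ is a commutator of the right multiplications by $x$ and $y$. It acts on the $j$-th summand of $M\cong\bigoplus_j(Me_j)^{\oplus\delta_j}$ by the scalar $|G|\tau_j/\delta_j$. Hence $\sum_{i,j}\Phi_{ij}\tau_je_i=0$ in $H'/[H',H']$.

By Lemma \ref{HH}, $\Phi\tau$ is a multiple of $\tau'$. Since $\delta^T\Phi=n\delta^T$ and $\delta^T\tau=\delta^T\tau'=1$, the multiple is $n$. The second identity follows in the same way from the right modules $e_iM$ and the matrix $p_{\gr M}D$.
\end{proof}

\begin{Lem}\label{tensor}
Let $M$ be a HC $H''$-$H'$-bimodule and $N$ a HC $H'$-$H$-bimodule, with $M_\dagger=V$ and $N_\dagger=W$. There are finite-dimensional $H''$-$H$-bimodules $T_1,T_2$ such that
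\[
E(M\otimes_{H'}N)=[V]E(N)+E(M)[W]-E(M)\,C\,E(N)-[T_1]+[T_2].
\]
\end{Lem}
\begin{proof}
Consider the Koszul complex with terms $M\otimes_G(\Lambda^kL\otimes N)$, $k=0,1,2$, and differentials
\begin{align*}
m\otimes v\otimes n&\mapsto mv\otimes n-m\otimes vn,\\
m\otimes(x\wedge y)\otimes n&\mapsto mx\otimes y\otimes n+m\otimes x\otimes yn-my\otimes x\otimes n-m\otimes y\otimes xn .
\end{align*}
It is a filtered complex of $H''$-$H$-bimodules. Let $T_k$ be its homology, so $T_0=M\otimes_{H'}N$. The associated graded complex computes $\operatorname{Tor}^{S\#G}_k(\gr M,\gr N)$. By \eqref{hilb}, its Euler characteristic is
\begin{equation}\label{euler}
p_{\gr M}\,D\,p_{\gr N}=p_Vp_WD^{-1}-p_VE_{\gr N}-E_{\gr M}\,p_W+E_{\gr M}\,D\,E_{\gr N}.
\end{equation}
For $k>0$ these Tor spaces are finite-dimensional, because $\gr M$ agrees away from the origin with the free right module $K_V$. So the spectral sequence has finitely many nonzero differentials. Each cancels two copies of a finite-dimensional $G$-bimodule in adjacent homological degrees. Hence $T_1,T_2$ are finite-dimensional, and $\sum(-1)^kp_{\gr T_k}$ differs from \eqref{euler} by a Laurent polynomial vanishing at $q=1$.

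Finally, $\gr T_0$ agrees away from the origin with $K_V\otimes_{S\#G}K_W=K_{V\otimes W}$. Subtract $p_Vp_WD^{-1}$ and put $q=1$.
\end{proof}

\subsection{The energy}
Let $C^+$ be the real symmetric matrix that is zero on $\delta$ and inverse to $C$ on $\delta^\perp$. It commutes with all $[V]$, and $CC^+C=C$. For $a,a'\in\R^I$ put
\[
Q_V(a',a)=\frac{\dim V}{2}\bigl(a'^{\,T}C^+a'+a^TC^+a\bigr)-a'^{\,T}[V]C^+a .
\]
Extend $\tau$ linearly to the centre of $\C G$, and write $a=\tau(b)$ and $a'=\tau(b')$. The virtual representation $\sum a_jU_j$ has character $g\mapsto b(g^{-1})=\overline{b(g)}$. On characters, $[V]$ is multiplication by $\chi_V$ and $C$ is multiplication by $2-\chi_L$. So orthogonality of characters gives
\begin{equation}\label{squares}
Q_V(a',a)=\frac1{2|G|}\sum_{g\ne1}\frac{\|b'(g)\,g_V-b(g)\,\mathrm{id}_V\|^2}{2-\chi_L(g)}\ \ge\ 0 .
\end{equation}
The norm is the Hilbert--Schmidt norm for an invariant Hermitian form on $V$.

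Fix an $\R$-linear map $\ell:\C\to\R$, and apply it to vectors coordinatewise. Put $a=\ell(\tau)$, $a'=\ell(\tau')$, and so on. The matrices in \eqref{findim} and Lemma \ref{linear} are integral, so those identities also hold for $a,a'$. Define the \emph{energy} of a HC $H'$-$H$-bimodule by
\[
\varepsilon(M)=a'^{\,T}E(M)\,a+Q_{M_\dagger}(a',a).
\]
It is additive in exact sequences. By \eqref{findim} it vanishes on finite-dimensional bimodules.

\begin{Prop}\label{leibniz}
We have $\varepsilon(M\otimes_{H'}N)=\rk N\cdot\varepsilon(M)+\rk M\cdot\varepsilon(N)$. Moreover, $\varepsilon(M)=0$ for every HC $H$-$H$-bimodule $M$.
\end{Prop}
\begin{proof}
Use the notation of Lemma \ref{tensor}. Put $m=\dim V$, $n=\dim W$, $E_1=E(M)$ and $E_2=E(N)$. That lemma, \eqref{findim} and Lemma \ref{linear} give
\begin{align*}
a''^{\,T}E(M\otimes N)a
&=a''^{\,T}([V]-E_1C)E_2a+a''^{\,T}E_1([W]-CE_2)a+(a''^{\,T}E_1C)\,C^+(CE_2a)\\
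&=m\,a'^{\,T}E_2a+n\,a''^{\,T}E_1a'+(a''^{\,T}[V]-ma'^{\,T})\,C^+([W]a-na').
\end{align*}
Expanding the last term shows that it equals $nQ_V(a'',a')+mQ_W(a',a)-Q_{V\otimes W}(a'',a)$. This proves the first assertion.

The map $M(eMe)\to M$ has kernel and cokernel of rank zero. So does $M(B_1)\to M(B_2)$ whenever $B_1\to B_2$ does. Hence $\varepsilon(M)$ depends only on the isomorphism class of $eMe$ in $\HCb$. By Proposition \ref{dagger}, $\HCb(\sA_c,\sA_c)$ is semisimple with finitely many simple objects. So $\varepsilon(M)/\rk M$ is bounded on HC $H$-$H$-bimodules of positive rank. By the first assertion, passing to $M^{\otimes k}$ multiplies this ratio by $k$. Hence the ratio is zero.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
By Proposition \ref{dagger}, we may assume that $c,c'$ are dominant, and we need only determine which representations occur.

Suppose $c'(g)g_V=c(g)\,\mathrm{id}_V$ for all $g$. On the right $H$-module $V\otimes H$, let $G$ act diagonally on the left, and let $x,y$ act by left multiplication on $H$. Then $[x,y]$ acts by
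\[
\sum c(g)\,\mathrm{id}_V\otimes g=\sum c'(g)\,g_V\otimes g,
\]
which is the action of $c'$. So $V\otimes H$ is a HC $H'$-$H$-bimodule, and
\begin{equation}\label{model}
B=e(V\otimes H)e\quad\text{is HC, with}\quad \gr B=(V\otimes S)^G.
\end{equation}

Conversely, let $B$ be HC of positive rank, and put $V=B_\dagger$. The dual $B^\vee=\Hom_{\sA_c^{op}}(B,\sA_c)$ is nonzero, since $\sA_c$ is a Noetherian domain and $B$ is a finitely generated right module that is not torsion. Give $B^\vee$ its natural filtration. Then $\gr B^\vee$ embeds in the torsion-free module $\Hom_R(\gr B,R)$. Condition \eqref{HC} follows from the identity
\[
f\phi(b)-\phi(f'b)=[f,\phi(b)]-\phi(f'b-bf)
\]
for matching $f',f$. So $B^\vee$ is a HC $\sA_c$-$\sA_{c'}$-bimodule of positive rank.

Let $M$ and $N$ be the quotients of $M(B)$ and $M(B^\vee)$ by their largest finite-dimensional sub-bimodules. Take $\ell=\operatorname{Re}+t\operatorname{Im}$ with $t>0$ small. By dominance, $a$ and $a'$ have nonnegative entries. By Lemma \ref{defect} and \eqref{squares},
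\[
\varepsilon(M)\ge Q_V(a',a)\ge0,\qquad \varepsilon(N)\ge0 .
\]
Proposition \ref{leibniz} gives
\[
\rk N\cdot\varepsilon(M)+\rk M\cdot\varepsilon(N)=\varepsilon(M\otimes_HN)=0.
\]
Therefore $Q_V(a',a)=0$.

The pairs $(\tau(b'),\tau(b))$ with $b'(g)g_V=b(g)\,\mathrm{id}_V$ for all $g\ne1$ form a complex linear subspace of $\C^I\times\C^I$. By \eqref{squares}, it contains $\operatorname{Re}(\tau',\tau)+t\operatorname{Im}(\tau',\tau)$ for all small $t>0$. So it contains the real and imaginary parts of $(\tau',\tau)$, and hence $(\tau',\tau)$ itself. The condition at $g=1$ is automatic. \qed

\section{Proof of Theorem \ref{B}}\label{general}

By Proposition \ref{dagger}, we may assume $\lambda_i=\tau(c_i)$ and $\lambda'_i=\tau(c'_i)$ for all $i\ge1$. We must show that a representation satisfying \eqref{central} occurs if and only if it satisfies \eqref{local}.

\subsection{Necessity}
We use the restriction to a slice from \cite[\S2.4]{L1}, checking that it allows two parameters. Let $\widehat\bB$ be the completion at $y_i$ of the Rees bimodule of $B$. It is an $\hbar$-flat $\widehat\bA'$-$\widehat\bA$-bimodule satisfying \eqref{HC}.

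By (F4), the two copies of each Weyl generator $u$ match. The operators $b\mapsto h^{-1}(ub-bu)$ commute and act as constant vector fields in the variables $u$. Taylor's formula, as in \cite[Proposition 3.3.1]{L4}, gives $\widehat\bB=\widehat{\mathbb W}\,\widehat\otimes\,\bB^0$, where $\bB^0$ is their common kernel. This is a finitely generated bimodule over the completed slice algebras.

Let $a',a$ be the elements in (F4) that compare the Euler derivations. Modulo $h$ they have the same Hamiltonian vector field. So after adding a constant we may assume that they match. Then
\[
\mathsf{eu}_0(b)=\mathsf{eu}(b)+h^{-1}(a'b-ba)
\]
is an operator on $\widehat\bB$ compatible with the derivations $\mathsf{eu}_0$ on both sides. It preserves $\bB^0$. The slice algebras are positively graded, so $\bB^0$ is the product of the finite-dimensional generalized eigenspaces of $\mathsf{eu}_0$.

Grade the direct sum of these eigenspaces by the integer part of the real part of the eigenvalue. The result is the Rees bimodule of a HC $\sA_{c_i'}$-$\sA_{c_i}$-bimodule $\underline B$, and
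\[
(\gr B)^{\wedge_{y_i}}\cong\C[[u]]\,\widehat\otimes\,(\gr\underline B)^{\wedge_0}.
\]
By (V3), $\underline B_\dagger\cong\varphi_i^*B_\dagger$. Theorem \ref{A} now gives \eqref{local}.

\subsection{Sufficiency}
Let $V$ be irreducible and satisfy \eqref{central} and \eqref{local}. Put $\cB=\cB_V$, $\cV=\cB/\hbar$ and $M_k=H^0(\Yr,\cB/\hbar^k)$. Let $N_k\subset M_1$ be the image of $M_k$. By Proposition \ref{dagger}(2), we must find a nonzero homogeneous global section of $\cB$.

\smallskip\noindent\emph{Step 1: on $Z=\widehat Y_i^\times$, every section of $\cV$ lifts to all orders in $\hbar$.}
Let $\widehat\cB$ be the lattice on $Z$ obtained from $\cB$ by extension of scalars on the right. By \eqref{local}, the bimodule \eqref{model} is defined for $\varphi_i^*V$. Tensor its Rees bimodule with $\mathbb W$ and complete. By (F4), the result is an $\widehat\bA'$-$\widehat\bA$-bimodule $\mathbf N$ satisfying \eqref{HC}. It defines a lattice $\mathcal N$ on $Z$, and
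\[
\mathbf N/\hbar=(V\otimes\C[[x,y,u]])^{G_i}=H^0(Z,\mathcal N/\hbar).
\]
So every section of $\mathcal N/\hbar$ lifts, and it suffices to prove $\mathcal N\cong\widehat\cB$.

By (V3), the flat bundle $\cE=\mathcal Hom(\mathcal N/\hbar,\widehat\cB/\hbar)$ pulls back to $\End(V)\otimes\cO_{\Disk^\times}$ as an equivariant bundle. By normality its connection matrix extends to $\Disk$, so the connection is trivial there. The flat section with value $\mathrm{id}_V$ at the origin is $G_i$-invariant and invertible. It gives an isomorphism $\mathcal N/\hbar\cong\widehat\cB/\hbar$ of twisted local systems.

Next, $H^1_\dR(\Disk^\times)=0$. Indeed, the complex of global forms is the formal de Rham complex of $\Disk$, and $\partial/\partial x$ is injective on
\[
H^1(\Disk^\times,\cO)=\bigoplus_{m,n>0}\C[[u]]\,x^{-m}y^{-n}.
\]
Hence $H^1_\dR(Z,\cE)=0$, and Lemma \ref{lift}(1) gives $\mathcal N\cong\widehat\cB$.

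\smallskip\noindent\emph{Step 2: the $R$-module $M_1/N_k$ is supported outside $Y^\circ$.}
It embeds in $H^1(\Yr,\cB/\hbar^{k-1})$, which has a finite filtration by subquotients of $H^1(\Yr,\cV)$. So its support misses $\Yr$.

The natural maps
\[
H^p(\Yr,\cB/\hbar^k)\otimes_\bA\widehat\bA\to H^p(\widehat Y_i^\times,\widehat\cB/\hbar^k)
\]
are isomorphisms. For $k=1$ this is flat base change. The general case follows by the five lemma, as $\widehat\bA$ is flat over $\bA$. By Step 1, the support therefore misses $y_i$.

Finally, $N_k$ is stable under the operators $\nabla_f$. So the annihilator of $M_1/N_k$ is a Poisson ideal, and the support is a union of leaves. It therefore misses all of $Y_i$.

\smallskip\noindent\emph{Step 3: the $N_k$ stabilize.}
Let $\cF_k$ be the direct image of $\cB/\hbar^k$ on $Y^\circ$. By Step 2, each map $\cF_k\to\cF_1$ is onto. By induction on $k$, the sequences
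\[
0\to\cF_1\xrightarrow{\hbar^k}\cF_{k+1}\to\cF_k\to0
\]
are then exact. Let $\beta_k:M_k\to H^1(Y^\circ,\cF_1)$ be the connecting map. For $m\in M_{k-1}$ we have $\beta_k(\hbar m)=\beta_{k-1}(m)$. So the images of the $\beta_k$ form an increasing chain of $R$-submodules.

By (V3), $\cF_1$ is maximal Cohen--Macaulay. Since $Y\setminus Y^\circ$ has codimension at least $4$, the $R$-module $H^1(Y^\circ,\cF_1)$ is finitely generated \cite[Exp.~VIII, Cor.~2.3]{SGA2}. So $\operatorname{im}\beta_k=\operatorname{im}\beta_{k-1}$ for large $k$. For such $k$, any element of $M_k$ can be changed by an element of $\hbar M_{k-1}$ so that it lifts to $M_{k+1}$. Thus $N_{k+1}=N_k$.

\smallskip
The stable module $N_k$ is nonzero by Step 2. Take a nonzero homogeneous element of it. Its homogeneous lifts to the $M_k$ form an inverse system of nonempty finite-dimensional affine spaces. Such a system has a nonempty limit, and a point of the limit is the required section of $\cB$. \qed

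\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{C}]
For $\lambda'=\lambda$, condition \eqref{central} says that $V$ is a representation of $\Gamma$. Condition \eqref{local} says that $\Gamma_\lambda$ acts trivially. Losev constructs a full monoidal embedding $\HCb(A_\lambda,A_\lambda)\to\Rep\Gamma$ for every $Y$ \cite[\S4]{L1}. By \cite[Corollary 4.5]{L1} and (V2), it agrees with our $\dagger$ on objects. Theorem \ref{B} identifies its image, which proves (2).

Conjecture 1.1 of \cite{L1} has two parts. The first asserts that there is a smallest normal subgroup $N\subset G$ such that the $W^a$-orbit of $c$ meets $\C N$. The subgroup $G_c$ is normal and $\bar c\in\C G_c$. Suppose that $N$ is normal and $c^0\in\C N$ lies in the orbit. The construction \eqref{model} does not use dominance, so $\C[G/N]$ occurs for the pair $(c^0,c^0)$. By Theorem \ref{A}, $G_c$ acts trivially on $\C[G/N]$. Thus $G_c\subset N$.

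The second part asserts that irreducible HC $\sA_c$-bimodules with full support correspond to irreducible representations of $G/G_c$. By Theorem \ref{A}, it suffices to represent each simple object of $\HCb$ by an irreducible bimodule, which is then unique. Since $\C^2/G$ has a symplectic resolution, the domain $\sA_c$ has finite length as a bimodule \cite{L5}. So it has a smallest nonzero ideal $J$. Let $B_V\neq0$ be as in the proof of Proposition \ref{dagger}. Every nonzero sub-bimodule of $B_V$ has finite codimension, and therefore contains $B_VJ\ne0$. So $B_VJ$ is irreducible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
(1) If $\lambda'\in W_Y^{ae}\lambda$, then (F1) and (F2) give a bimodule of rank one. Conversely, let $B$ have rank one. The line bundle $\gr B|_{\Yr}$ extends to the smooth variety $\Xr$. After tensoring $B$ with a translation bimodule, which moves $\lambda'$ within its $W^{ae}_Y$-orbit, we may assume that $\gr B|_{\Yr}$ is trivial.

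By (V1), its $|\hG|$-th power is $\bigotimes\cL_j^{|\hG|\nu_j}$. Hence $\nu=0$, and $B_\dagger$ is trivial by (V2). Now \eqref{local} gives $c_i'=c_i$ for all $i$. So $\bar\lambda'=\bar\lambda$, and $\lambda'\in W^{ae}_Y\lambda$ by Lemma \ref{dominant}.

(2) In the listed types, $\zeta=-\mathrm{id}_L$ lies in the commutator subgroup of $G$. Take
\[
c=1+\kappa\zeta,\qquad c'=1-\kappa\zeta,\qquad 0<\kappa<1 .
\]
The coordinates of $\tau(c)$ and $\tau(c')$ are $\delta_j(1\pm\kappa)/|G|$, so both parameters are dominant. By Theorem \ref{A}, $\HCb(\sA_{c'},\sA_c)$ is the category of representations on which $\zeta$ acts by $-1$. It contains $L$, but it contains no one-dimensional representation. So the category is nonzero, while $\tau(c')\notin W_Y^{ae}\tau(c)$ by (1).
\end{proof}

For example, in type $D_4$ this category has a single simple object, of rank $2$, whereas $\HCb(\sA_c,\sA_c)$ has four simple objects, each of rank $1$.

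\end{document}
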